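\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,cite}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Id}{\mathrm{I}}
\newcommand{\normal}{\mathsf{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\KL}{\mathsf{KL}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cov}{\mathsf{Cov}}
\DeclareMathOperator{\var}{\mathsf{Var}}
\DeclareMathOperator{\diag}{diag}

\title{A Convex Gaussian Min-Max Theorem for Arbitrary Correlations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The convex Gaussian min-max theorem gives the exact high-dimensional behavior of optimization problems driven by an IID Gaussian matrix. Its known extensions each require a special covariance structure. This paper treats Gaussian matrices with an arbitrary covariance, subject only to being bounded by a multiple of the IID covariance. The objective may be non-smooth, constrained and non-separable. It is shown that the saddle point of any strongly convex-concave problem, and more generally the solution of a strongly monotone inclusion, can be coupled to an explicit function of one Gaussian vector, with normalized error $N^{-1/6}$ up to logarithms in dimension $N$. The parameters solve a nonlinear version of the matrix Dyson equation, which always has a solution and determines a unique distribution. On bounded domains the optimal value is obtained without strong convexity. The proof uses approximate message passing with a matrix-valued correction term. The results are applied to regression with time-series covariates, sums of Kronecker products, and general variance profiles.
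\end{abstract}

\section{Introduction}

Regularized regression, classification and many other convex estimation methods can be written as saddle-point problems of the form
\begin{align}
\Phi(A)=\min_{w\in\R^d}\max_{u\in\R^n}\ \langle u,Aw\rangle+\psi(w,u), \label{eq:minmax}
\end{align}
where $A$ is an $n\times d$ data matrix and $\psi$ is convex in $w$ and concave in $u$. When $A$ has IID Gaussian entries, the convex Gaussian min-max theorem (CGMT) \cite{gordon,stojnic,toh} replaces the matrix by two Gaussian vectors. The saddle point is then described by a few scalar equations. Much of the exact theory of high-dimensional estimation rests on this reduction.

The reduction is tied to the covariance of $A$. Gordon's inequality applies because the covariance of $\langle u,Aw\rangle$ is a product $\langle u,u'\rangle\langle w,w'\rangle$, and the argument extends to sums of products of positive semidefinite kernels. A general covariance has no such form. Dependent samples, spatially correlated measurements and vector-valued outputs have therefore been handled one structure at a time.

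For quadratic $\psi$ the situation is different. The problem is then linear, and random matrix theory describes it for very general correlations through the matrix Dyson equation \cite{hrs,aek,bbvh}. This raises the question of whether there is an equally general description for every convex-concave $\psi$. The present paper answers it affirmatively.

The starting point is an idea of Rossetti, Nazer and Reeves \cite{opamp}. They showed that approximate message passing (AMP) remains Gaussian when the data matrix is passed through a linear operator, provided that the scalar correction term is replaced by a matrix. Their purpose was to study partial updates. However, every correlated Gaussian matrix is the image of an IID matrix under a linear operator, so the same idea can be used as a proof technique for \eqref{eq:minmax}.

\subsection{Overview of Main Results}

\paragraph*{Fixed-point equations.}
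With $N=n+d$ and $x=(w,u)$, the optimality condition for \eqref{eq:minmax} is
\begin{align}
Xx\in T(x),\qquad X=\begin{bmatrix}0&-A^\top\\ A&0\end{bmatrix},\qquad T=\big(\partial_w\psi,\ \partial_u(-\psi)\big). \label{eq:kkt}
\end{align}
The covariance of $X$ enters through the linear map $\cS(M)=\E[XMX^\top]$. We compare the solution $x^*$ of \eqref{eq:kkt} with
\begin{align}
x=(T+B)^{-1}(g),\qquad g\sim\normal(0,Q), \label{eq:aux}
\end{align}
where the deterministic $N\times N$ matrices $Q$ and $B$ satisfy
\begin{align}
Q=\cS\big(\E[xx^\top]\big),\qquad B=\cS\big(\E[\partial x/\partial g]\big). \label{eq:fpintro}
\end{align}
Theorem~\ref{thm:fp} shows that these equations can always be solved and that all solutions give the same distribution.

\paragraph*{Gaussian coupling.}
Suppose that the covariance matrix of the entries of $X$ has operator norm $O(1/N)$ and that $T$ is strongly monotone. Theorem~\ref{thm:main} gives a coupling of $X$ and $g$ under which
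\begin{align*}
\frac1N\E\|x^*-x\|^2+\frac1N\E\|Xx^*+Bx^*-g\|^2=O\big(N^{-1/3}\log^3N\big).
\end{align*}
No product structure, decay of correlations, or lower bound on the covariance is assumed. Theorem~\ref{thm:value} gives the optimal value.

\paragraph*{Proof via linear operator AMP.}
We run AMP at a slightly regularized solution of \eqref{eq:fpintro}, with $B$ as the correction matrix. Three facts are then proved. The state evolution converges geometrically for every strongly monotone $T$. The relative entropy between the state evolution and the true iterates is $o(N)$. Finally, the equations \eqref{eq:fpintro} are stable under perturbations. The first and third facts both come from Gaussian integration by parts and the skew-symmetry of $X$.

\subsection{Case Study: Regression with Time-Series Covariates}\label{sec:case}

Let $y=A\beta+\varepsilon$, with $\beta$ and $\varepsilon$ fixed, and consider
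\begin{align*}
\hat\beta=\arg\min_{b\in\R^d}\ \ell(y-Ab)+\varphi(b).
\end{align*}
The loss $\ell$ is convex with Lipschitz gradient, and the penalty $\varphi$ is closed, proper and strongly convex. Neither has to be separable. Assume that $\nabla\ell(\varepsilon)$ and some subgradient of $\varphi$ at $\beta$ have norm $O(\sqrt N)$. This is \eqref{eq:minmax} with $w=b-\beta$ and
\begin{align*}
\psi(w,u)=\varphi(\beta+w)-\langle u,\varepsilon\rangle-\ell^*(-u),
\end{align*}
where $\ell^*$ is the convex conjugate. Theorem~\ref{thm:main} applies whenever the rows of $\sqrt N A$ form a centered stationary Gaussian process whose spectral density is bounded in operator norm.

The equations simplify when the $i$-th row is a moving average $\sum_{k}R_k^\top z_{i-k}$ with IID $z_i\sim\normal(0,\Id/N)$ and $\sum_k\|R_k\|_{op}=O(1)$. The order of the moving average may grow with $N$. By Section~\ref{sec:kron}, $Q$ and $B$ can be taken block diagonal, and \eqref{eq:aux} splits into
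\begin{align*}
g_w\in\partial\varphi(\beta+w)+B_ww,\qquad u=-\nabla\ell(\varepsilon-g_u+B_uu).
\end{align*}
The Gaussian vectors $g_w$ and $g_u$ are independent. The matrices $Q_u$ and $B_u$ are Toeplitz, while $Q_w$ and $B_w$ are linear combinations of the products $R_k^\top R_l$. The error $\hat\beta-\beta$ is close to $w$, and the debiased statistic
\begin{align*}
A^\top\nabla\ell(y-A\hat\beta)+B_w(\hat\beta-\beta)
\end{align*}
is close to $g_w\sim\normal(0,Q_w)$, both in normalized Wasserstein distance.

\subsection{Related Work}

The CGMT originates in the work of Gordon \cite{gordon}, Stojnic \cite{stojnic}, and Thrampoulidis, Oymak and Hassibi \cite{toh}. A single Kronecker product covariance is handled by a change of variables; see \cite{cmw} for the Lasso. The closest extensions are those of Akhtiamov et al.\ \cite{akh}, for independent blocks with different covariances, Mallory, Huang and Austern \cite{mha}, for sums of Kronecker products of positive semidefinite matrices, and Bosch and Panahi \cite{bp}, for repeated features. Matrix-valued variables have been treated by AMP \cite{loureiro} and by the Kac--Rice formula \cite{ams}. Independent entries with a variance profile are studied in \cite{bhx,han}. We are not aware of a result for non-quadratic objectives that allows an unstructured covariance. A recent discussion of the available tools and their limits is in \cite[Section~4.2]{survey}.

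Using AMP to analyze a convex estimator goes back to Bayati and Montanari \cite{bm} and Donoho and Montanari \cite{dm}. Starting the recursion at its fixed point and tracking the correlation of consecutive iterates is an idea of Bolthausen \cite{bolt}. Adding noise to remove degeneracies follows Berthier, Montanari and Nguyen \cite{bmn}.

The matrix-valued correction term and the statement of Gaussianity as a coupling are taken from \cite{opamp}. The theorem in that paper requires an operator of bounded Kronecker rank and a fixed number of iterations. Neither holds here, so we prove the comparison that we need directly. We use the explicit density of the trajectory after averaging over the matrix, a device that goes back to Ben Arous and Guionnet \cite{bag}, together with Talagrand's transportation inequality \cite{tal}. Non-asymptotic couplings for first-order methods with the standard Gaussian ensemble are given by Reeves \cite{reeves}.

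\section{Monotone Inclusions with Correlated Gaussian Matrices}

Fix $N\ge2$ and a parameter $\Lambda\ge2$. Throughout, $C$ denotes a quantity that may change from line to line and is at most $\Lambda^{c}$ for a universal constant $c$. We write $\|\cdot\|$ for the Euclidean norm, and $\|\cdot\|_{op}$, $\|\cdot\|_F$, $\|\cdot\|_1$ for the operator, Frobenius and trace norms. A square matrix $B$ is called \emph{monotone} if $B+B^\top\succeq0$.

\begin{assumption}\label{as:X}
$X$ is a centered, skew-symmetric, $N\times N$ Gaussian matrix such that $\var(\tr(H^\top X))\le\frac\Lambda N\|H\|_F^2$ for all $H\in\R^{N\times N}$.
\end{assumption}

\begin{assumption}\label{as:T}
$T$ is a maximal monotone operator on $\R^N$ such that $\langle\tau-\tau',x-x'\rangle\ge\|x-x'\|^2/\Lambda$ for all $\tau\in T(x)$ and $\tau'\in T(x')$. There exist $\bar x$ and $\bar\tau\in T(\bar x)$ with $\|\bar x\|,\|\bar\tau\|\le\Lambda\sqrt N$.
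\end{assumption}

For monotone $B$, Minty's theorem shows that $f_B=(T+B)^{-1}$ is single-valued, defined on all of $\R^N$, monotone and $\Lambda$-Lipschitz. In particular, $x^*=f_{-X}(0)$ is the unique solution of $Xx\in T(x)$.

The covariance $Q$ in \eqref{eq:aux} may be singular, so we encode the mean Jacobian by the integration by parts formula.

\begin{definition}\label{def:sol}
Let $Q\succeq0$, and let $B,J$ be monotone with $\|J\|_{op}\le\Lambda$. Set $g\sim\normal(0,Q)$, $x=f_B(g)$ and $M=\E[xx^\top]$. The triple $(Q,B,J)$ is a \emph{solution} if
\begin{align}
Q=\cS(M),\qquad B=\cS(J),\qquad \E[xg^\top]=JQ. \label{eq:fp}
\end{align}
\end{definition}

If $Q$ is invertible, the last equation says that $J=\E[\mathsf Df_B(g)]$, where $\mathsf D$ denotes the Jacobian.

\begin{theorem}\label{thm:fp}
Under Assumptions~\ref{as:X} and~\ref{as:T}, a solution exists. The joint distribution of $(g,x,Bx)$ is the same for all solutions.
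\end{theorem}

\begin{theorem}\label{thm:main}
Under Assumptions~\ref{as:X} and~\ref{as:T}, for every solution there is a coupling of $X$ and $g$ such that
\begin{align}
\E\|x^*-x\|^2+\E\|Xx^*+Bx^*-g\|^2\le CN^{2/3}\log^3N. \label{eq:main}
\end{align}
\end{theorem}

\begin{remark}
If $T(x)=Dx-h$ and $Q$ is invertible, then \eqref{eq:fp} gives $J=(D+\cS(J))^{-1}$. This is the matrix Dyson equation for the resolvent of $X$.
\end{remark}

\begin{remark}
Because $C$ is polynomial in $\Lambda$, the bound remains $o(N)$ when $\Lambda$ grows as a small power of $N$. Assumption~\ref{as:X} does exclude matrices with far fewer than $N^2$ degrees of freedom and norm of order one, such as Toeplitz or very sparse matrices. We do not treat non-Gaussian entries, and we do not claim that the exponent in \eqref{eq:main} is optimal.
\end{remark}

\subsection{Min-Max Problems}

Let $\psi$ be a closed proper convex-concave function with effective domain $\mathcal W\times\mathcal U$. The operator $T$ in \eqref{eq:kkt} is then maximal monotone \cite{rock}. It is strongly monotone when $\psi$ is strongly convex-concave. The matrix $X$ in \eqref{eq:kkt} satisfies Assumption~\ref{as:X} whenever $A$ is centered Gaussian with $\var(\tr(H^\top A))\le\frac{\Lambda}{2N}\|H\|_F^2$. For a solution with $x=(w,u)$, define
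\begin{align*}
\bar\Phi(\psi)=\E\big[\psi(w,u)+\langle u,(g-Bx)_u\rangle\big],
\end{align*}
where the subscript selects the last $n$ coordinates. By Theorem~\ref{thm:fp}, this number does not depend on the solution chosen.

\begin{theorem}\label{thm:value}
Suppose that $X$ in \eqref{eq:kkt} satisfies Assumption~\ref{as:X}.
\begin{enumerate}
\item If $T$ satisfies Assumption~\ref{as:T}, then $\E|\Phi(A)-\bar\Phi(\psi)|\le CN^{5/6}\log^{3/2}N$.
\item Suppose instead that $\mathcal W$ and $\mathcal U$ lie in centered balls of radius $\Lambda\sqrt N$, and that $T$ satisfies Assumption~\ref{as:T} except for strong monotonicity. Let $\psi_\mu=\psi+\frac\mu2(\|w\|^2-\|u\|^2)$. There is a universal constant $c_1>0$ such that, with $\mu=N^{-c_1}$,
\begin{align*}
\E|\Phi(A)-\bar\Phi(\psi_\mu)|\le CN^{1-c_1}.
\end{align*}
\end{enumerate}
\end{theorem}

\subsection{Reduced Equations}

In examples, $\cS$ is often a simple map plus negligible terms. The next result allows those terms to be dropped. Call a linear map $\cS_0$ on $\R^{N\times N}$ \emph{admissible} if it commutes with transposition, preserves positive semidefiniteness, and satisfies
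\begin{align}
\tr(\cS_0(M)M')=\tr(M\cS_0(M')),\qquad \|\cS_0(M)\|_{op}\le\tfrac\Lambda N\|M\|_1 \label{eq:adm}
\end{align}
for all $M,M'$.

\begin{theorem}\label{thm:reduced}
Let Assumptions~\ref{as:X} and~\ref{as:T} hold. Let $\cS_0$ be admissible with $\|\cS(M)-\cS_0(M)\|_1\le\rho\|M\|_1$ for all $M$. Then \eqref{eq:fp} with $\cS_0$ in place of $\cS$ has a solution. Every such solution satisfies \eqref{eq:main} with the right side replaced by $C(N^{2/3}\log^3N+\sqrt\rho\,N)$.
\end{theorem}

\section{Structured Covariance Models}

\subsection{Sums of Kronecker Products}\label{sec:kron}

Let $A=\sum_{k=1}^KL_kZR_k$, where $Z$ is a matrix of any size with IID $\normal(0,1/N)$ entries and $2(\sum_k\|L_k\|_{op}\|R_k\|_{op})^2\le\Lambda$. Then $X$ satisfies Assumption~\ref{as:X}. Let $\cS_0(M)$ be the block-diagonal part of $\cS(M)$, namely
\begin{align*}
\cS_0(M)=\diag\big(\E[A^\top M_{uu}A],\ \E[AM_{ww}A^\top]\big).
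\end{align*}
This map is admissible. Since $\E[ZHZ]=H^\top/N$, the lower off-diagonal block of $\cS(M)$ is
\begin{align*}
-\E[AM_{wu}A]=-\frac1N\sum_{k,l}L_k(R_kM_{wu}L_l)^\top R_l,
\end{align*}
and the upper block is similar. Theorem~\ref{thm:reduced} therefore applies with $\rho=\Lambda/N$. The reduced equations involve four $K\times K$ arrays of scalars:
\begin{align*}
Q_u&=\sum_{k,l}\frac{\E\langle R_kw,R_lw\rangle}{N}\,L_kL_l^\top, &
B_u&=\sum_{k,l}\frac{\tr(R_kJ_{ww}R_l^\top)}{N}\,L_kL_l^\top,\\
Q_w&=\sum_{k,l}\frac{\E\langle L_k^\top u,L_l^\top u\rangle}{N}\,R_k^\top R_l, &
B_w&=\sum_{k,l}\frac{\tr(L_k^\top J_{uu}L_l)}{N}\,R_k^\top R_l.
\end{align*}
For $K=1$ and identity factors, these are the usual four scalar equations. The choice $A=\Id_K\otimes Z$ gives problems with matrix variables, and shift matrices $L_k$ give the model of Section~\ref{sec:case}. For fixed $K$, results of this type appear in \cite{bp,loureiro,ams}. The bound here does not depend on $K$ itself, and solvability of the equations is a conclusion.

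\subsection{Variance Profiles}

Suppose that the entries of $X$ above the diagonal are independent, with arbitrary variances $s_{ij}=s_{ji}\le\Lambda/(2N)$, and put $s_{ii}=0$. Then
\begin{align*}
\cS(M)_{ij}=\one\{i=j\}\sum_ks_{ik}M_{kk}-s_{ij}M_{ji}.
\end{align*}
The first term defines an admissible map $\cS_0$. The second has Frobenius norm at most $\Lambda\|M\|_1/N$, and hence trace norm at most $\Lambda\|M\|_1/\sqrt N$. Theorem~\ref{thm:reduced} gives the bound $CN^{3/4}$ with diagonal matrices
\begin{align*}
Q_{ii}=\sum_ks_{ik}\E[x_k^2],\qquad B_{ii}=\sum_ks_{ik}J_{kk}.
\end{align*}
The profile need not be close to one of low rank, and $T$ need not act coordinatewise.

\subsection{Nonzero Means and Data-Dependent Labels}

A deterministic skew-symmetric mean can be subtracted from both sides of \eqref{eq:kkt} without affecting strong monotonicity. If $\psi$ depends on linear statistics of $A$, such as labels generated from $A\beta$, one can condition on these statistics. Gaussian conditioning does not increase the covariance, and the conditional mean can be moved into $T$. The theorems then hold conditionally, whenever the shifted operator satisfies Assumption~\ref{as:T}.

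\appendix

\section{The Fixed-Point Equations}

\subsection{Preliminary Bounds}

Write $X=\sum_a\xi_aX_a$, where the $\xi_a$ are IID standard Gaussian variables and the $X_a$ are deterministic and skew-symmetric. Then $\cS(M)=\sum_aX_aMX_a^\top$. Assumption~\ref{as:X} has the two equivalent forms
\begin{align}
\sum_a\tr(H^\top X_a)^2\le\frac\Lambda N\|H\|_F^2,\qquad \Big\|\sum_ah_aX_a\Big\|_F^2\le\frac\Lambda N\|h\|^2. \label{eq:flat}
\end{align}
The first form and Cauchy--Schwarz give $\|\cS(pq^\top)\|_{op}\le\frac\Lambda N\|p\|\|q\|$. A singular value decomposition then gives the bound in \eqref{eq:adm}. The trace identity in \eqref{eq:adm} follows from $X_a^\top=-X_a$. Thus $\cS$ is admissible.

Every admissible map $\cS_0$ preserves monotone matrices and satisfies $\|\cS_0(M)\|_{op}\le\Lambda\|M\|_{op}$ and $\|\cS_0(M)\|_1\le\Lambda\|M\|_1$. We also need the following two estimates, in which $\mathsf e_i$ is the standard basis:
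\begin{align}
\Big\|\sum_a\langle X_ap,q\rangle X_a\Big\|_F&\le\frac\Lambda N\|p\|\|q\|, \label{eq:b1}\\
\sum_i\|\cS(\mathsf e_iq^\top)\|_F^2=\sum_j\Big\|\sum_a(X_aq)_jX_a\Big\|_F^2&\le\frac\Lambda N\langle q,\cS(\Id)q\rangle\le\frac{\Lambda^2}N\|q\|^2. \label{eq:b2}
\end{align}
Both follow from \eqref{eq:flat}. The second bounds the Hilbert--Schmidt norm of the linear map $p\mapsto\cS(pq^\top)$. By transposition it also applies to $p\mapsto\cS(qp^\top)$.

A net argument gives $\mathbb P[\|X\|_{op}>C]\le e^{-N}$ and $\E\|X\|_{op}^8\le C$. Strong monotonicity gives
\begin{align}
\|f_B(g)\|\le\|\bar x\|+\Lambda\|g-\bar\tau-B\bar x\|,\qquad \|f_B(g)-f_{B'}(g)\|\le\Lambda\|B-B'\|_{op}\|f_B(g)\|. \label{eq:res}
\end{align}
In particular, $\E\|x^*\|^4+\E\|Xx^*\|^4\le CN^2$.

\subsection{Existence}

Let $\eta\in[0,1]$ and $\rho\in[0,1/(4\Lambda)]$. A triple as in Definition~\ref{def:sol} is an \emph{$(\eta,\rho)$-solution} if
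\begin{align*}
\|Q-\cS(M)-\eta\Id\|_1\le\rho N,\qquad \|B-\cS(J)\|_{op}\le\rho,\qquad \E[xg^\top]=JQ.
\end{align*}

\begin{lemma}\label{lem:exist}
The following holds for $\cS$ and for any admissible map in its place. Every $(\eta,\rho)$-solution satisfies $\|B\|_{op}\le C$ and $\tr M+\tr Q\le CN$. If $\rho=0$, then also $\|Q\|_{op}\le C$. An $(\eta,0)$-solution exists for every $\eta\in[0,1]$.
\end{lemma}

\begin{proof}
We have $\|B\|_{op}\le\Lambda^2+1$. By the trace identity in \eqref{eq:adm},
\begin{align*}
\E\langle g-Bx,x\rangle=\tr(JQ)-\tr(BM)=\tr\big(J(Q-\cS(M))\big)-\tr\big((B-\cS(J))M\big)\le2\Lambda N+\rho\tr M.
\end{align*}
Since $g-Bx\in T(x)$ and $\E g=0$,
\begin{align*}
\frac1\Lambda\E\|x-\bar x\|^2\le\E\langle g-Bx-\bar\tau,x-\bar x\rangle\le\rho\tr M+C\sqrt{N\tr M}+CN.
\end{align*}
Now $\tr M\le2\E\|x-\bar x\|^2+2\Lambda^2N$ and $2\rho\le1/(2\Lambda)$. Hence $\tr M\le C_0N$ for some $C_0\le C$. The bounds on $Q$ follow from admissibility.

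For existence, first let $\eta>0$. Consider the compact convex set of pairs $(Q,B)$ with $\eta\Id\preceq Q\preceq(\eta+2\Lambda C_0)\Id$, $B$ monotone and $\|B\|_{op}\le\Lambda^2$. For such a pair, put $J=\E[xg^\top]Q^{-1}=\E[\mathsf Df_B(g)]$. This matrix is monotone and has norm at most $\Lambda$. Let $\theta=2C_0N/\max\{\tr M,2C_0N\}$. The map
\begin{align*}
(Q,B)\mapsto\big(\theta\cS(M)+\eta\Id,\ \theta\cS(J)\big)
\end{align*}
sends the set into itself and is continuous by \eqref{eq:res}. It has a fixed point by Brouwer's theorem. This fixed point is an $(\eta,0)$-solution for the admissible map $\theta\cS$, so $\tr M\le C_0N$ and $\theta=1$.

Finally, let $\eta\to0$ along a subsequence on which $(Q,B,J)$ converges. Both $M$ and $\E[xg^\top]$ are continuous in $(Q,B)$, so the limit is a $(0,0)$-solution.
\end{proof}

If $g'$ is any centered vector that is jointly Gaussian with $g$, then regressing $g'$ on $g$ and using $\E[xg^\top]=JQ$ gives
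\begin{align}
\E[xg'^\top]=J\,\E[gg'^\top]. \label{eq:stein}
\end{align}

\subsection{Stability}

\begin{lemma}\label{lem:stab}
Consider an $(\eta,\rho)$-solution and an $(\eta',\rho')$-solution for $\cS$, and let $\delta=\eta+\eta'+\sqrt\rho+\sqrt{\rho'}$. There is a coupling of $g$ and $g'$ such that
\begin{align*}
\E\|x-x'\|^2+\E\|g-g'\|^2+\E\|Bx-B'x'\|^2\le C\delta N.
\end{align*}
\end{lemma}

\begin{proof}
\emph{Choice of coupling.} Put $P=\cS(M)+\eta\Id$ and $P'=\cS(M')+\eta'\Id$. Given $\Gamma$ with $\|\Gamma\|_{op}\le1$, let $\zeta,\zeta'$ be jointly Gaussian standard vectors with $\E[\zeta\zeta'^\top]=\Gamma$. Set $g=Q^{1/2}\zeta$, $g'=Q'^{1/2}\ze'$ and $K(\Gamma)=\E[xx'^\top]$. The matrix
\begin{align*}
\begin{bmatrix}P&\cS(K(\Gamma))\\ \cS(K(\Gamma))^\top&P'\end{bmatrix}
\end{align*}
is positive semidefinite, because it dominates the covariance of $(Xx,Xx')$ for an independent $X$. Consequently the convex set
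\begin{align*}
\big\{\tilde\Gamma:\ \|\tilde\Gamma\|_{op}\le1,\ P^{1/2}\tilde\Gamma P'^{1/2}=\cS(K(\Gamma))\big\}
\end{align*}
is nonempty. This correspondence has a closed graph since $K$ is continuous. Kakutani's theorem provides $\Gamma$ with $P^{1/2}\Gamma P'^{1/2}=\cS(K)$, where $K=K(\Gamma)$. We use this $\Gamma$.

The Powers--St{\o}rmer inequality \cite{ps} gives $\|Q^{1/2}-P^{1/2}\|_F^2\le\|Q-P\|_1\le\rho N$, and likewise for the primed matrices. With Lemma~\ref{lem:exist}, this yields
\begin{align}
\|Q-\cS(M)\|_1+\|Q'-\cS(M')\|_1+\|\E[gg'^\top]-\cS(K)\|_1\le C\delta N. \label{eq:close}
\end{align}

\emph{The first two terms.} Write $\approx$ for equality up to $C\delta N$. By \eqref{eq:stein}, \eqref{eq:close} and \eqref{eq:adm},
\begin{align*}
\E\langle g-g',x\rangle=\tr\big(J(Q-\E[gg'^\top])\big)\approx\tr\big(J\cS(M-K)\big)=\E\langle\cS(J)x,x-x'\rangle\approx\E\langle Bx,x-x'\rangle.
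\end{align*}
Adding the same relation with the roles exchanged gives
\begin{align*}
\E\big\langle(g-Bx)-(g'-B'x'),\,x-x'\big\rangle\approx0.
\end{align*}
The left side is at least $\E\|x-x'\|^2/\Lambda$. By \eqref{eq:close} again,
\begin{align*}
\E\|g-g'\|^2\approx\tr\cS\big(\E[(x-x')(x-x')^\top]\big)\le\Lambda\E\|x-x'\|^2.
\end{align*}

\emph{The third term.} Let $\Delta=J-J'$. It suffices to bound $\cS(\Delta)x$, because $Bx-B'x'$ differs from $B'(x-x')+\cS(\Delta)x$ by at most $(\rho+\rho')\|x\|$. By Cauchy--Schwarz,
\begin{align*}
\E\|\cS(\Delta)x\|^2\le\|\cS(\Id)\|_{op}\sum_a\E\|\Delta X_ax\|^2\le\Lambda\tr(\Delta\cS(M)\Delta^\top)\le\Lambda\E\|\Delta g\|^2+C\delta N.
\end{align*}
By \eqref{eq:stein}, both $x-Jg$ and $x'-J'g'$ are uncorrelated with $(g,g')$. Hence $\E\|Jg-J'g'\|^2\le\E\|x-x'\|^2$. Since $\Delta g=(Jg-J'g')-J'(g-g')$, we obtain $\E\|\Delta g\|^2\le C\delta N$.
\end{proof}

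\section{Linear Operator AMP at a Fixed Point}\label{app:amp}

Fix $\eta\in[1/N,1]$ and an $(\eta,0)$-solution $(Q,B,J)$. Write $f=f_B$, so that $J=\E[\mathsf Df(g)]$. Set $t=\lceil2\Lambda^3\log N\rceil+2$. We compare two distributions for $(g_0,\dots,g_t)$. In both, $g_0\sim\normal(0,Q)$, $x_s=f(g_s)$ for $s\ge0$, and $x_{-1}=0$.

The first distribution $\mathsf P$ is that of the AMP recursion
\begin{align}
g_{s+1}=Xx_s+Bx_{s-1}+\sqrt\eta\,n_s,\qquad 0\le s<t, \label{eq:amp}
\end{align}
where $g_0$, $X$ and the standard Gaussian vectors $n_s$ are independent. The correction matrix is $B=-\E[XJX]$. This is the correction of \cite{opamp}, up to lower-order terms, written without a Kronecker decomposition.

The second distribution $\mathsf G$ is the state evolution. Under $\mathsf G$, the vector $(g_1,\dots,g_t)$ is centered Gaussian and independent of $g_0$, with covariance defined recursively by
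\begin{align}
\E[g_{s+1}g_{r+1}^\top]=\cS\big(\E[x_sx_r^\top]\big)+\eta\one\{s=r\}\Id,\qquad 0\le s,r<t. \label{eq:se}
\end{align}
At each stage the right side is the covariance of the vectors $Xx_s+\sqrt\eta\,n_s$ with independent $X$ and $n_s$, so the definition is valid. By induction, every $g_s$ has distribution $\normal(0,Q)$. All expectations in this appendix are under $\mathsf G$.

\subsection{Convergence of the State Evolution}

\begin{lemma}\label{lem:conv}
$\E\|g_t-g_{t-1}\|^2+\E\|x_{t-1}-x_{t-2}\|^2\le C\eta N$.
\end{lemma}

\begin{proof}
For $s\ge1$, put $e_s=g_s-g_{s-1}$, $d_s=x_s-x_{s-1}$ and $a_s=\E\langle e_s,Je_s\rangle$. By \eqref{eq:stein}, $\E\langle e_s,d_s\rangle=a_s$. Since $g_s-Bx_s\in T(x_s)$ and $\|B\|_{op}\le\Lambda^2$, strong monotonicity gives
\begin{align}
a_s\ge\E\langle d_s,Bd_s\rangle+\frac1\Lambda\E\|d_s\|^2\ge(1+\Lambda^{-3})\,\E\langle d_s,Bd_s\rangle. \label{eq:lyap}
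\end{align}
By \eqref{eq:se}, $\cov(e_{s+1})=\cS(\E[d_sd_s^\top])+2\eta\Id$. Using \eqref{eq:adm} and $B=\cS(J)$,
\begin{align*}
a_{s+1}=\E\langle d_s,Bd_s\rangle+2\eta\tr J\le\frac{a_s}{1+\Lambda^{-3}}+2\eta\Lambda N.
\end{align*}
We have $a_1\le CN$ and $(1+\Lambda^{-3})^{-(t-2)}\le1/N$, so $a_{t-1}\le C\eta N$. Then \eqref{eq:lyap} gives $\E\|d_{t-1}\|^2\le\Lambda a_{t-1}$. Finally, $\E\|e_t\|^2\le\Lambda\E\|d_{t-1}\|^2+2\eta N$.
\end{proof}

\subsection{Relative Entropy}

\begin{lemma}\label{lem:kl}
$\KL(\mathsf G\,\|\,\mathsf P)\le Ct^3/\eta^2$.
\end{lemma}

\begin{proof}
\emph{Step 1: The density of $\mathsf P$.} Let $Y=(g_1,\dots,g_t)$. Define $z\in\R^{tN}$ and $\hat\Sigma\in\R^{tN\times tN}$ by their blocks
\begin{align*}
z_s=g_{s+1}-Bx_{s-1},\qquad \hat\Sigma_{sr}=\cS(x_sx_r^\top)+\eta\one\{s=r\}\Id,\qquad 0\le s,r<t.
\end{align*}
Under $\mathsf P$, the density of $Y$ given $(g_0,X)$ is the product over $s$ of the $\normal(0,\eta\Id)$ densities at $z_s-Xx_s$. For a fixed trajectory, the vectors $Xx_s$ are jointly Gaussian. Integrating over $X$ therefore gives the $\normal(0,\hat\Sigma)$ density at $z$.

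Under $\mathsf G$ we have $Y\sim\normal(0,\Sigma)$ with $\Sigma=\E\hat\Sigma$. By concavity of $\log\det$,
\begin{align}
2\KL(\mathsf G\,\|\,\mathsf P)=\E[z^\top\hat\Sigma^{-1}z]-tN+\E\log\det\hat\Sigma-\log\det\Sigma\le\E[z^\top\hat\Sigma^{-1}z]-tN. \label{eq:kl1}
\end{align}

\emph{Step 2: Cancellation of the leading terms.} Let $\lambda=\Sigma^{-1}Y$, with blocks $\lambda_0,\dots,\lambda_{t-1}$, and let $\epsilon=z-\hat\Sigma\lambda$. Then
\begin{align*}
z^\top\hat\Sigma^{-1}z=2\lambda^\top z-\lambda^\top\hat\Sigma\lambda+\epsilon^\top\hat\Sigma^{-1}\epsilon.
\end{align*}
Gaussian integration by parts reads $\E[\lambda_sF]=\E[\nabla_{g_{s+1}}F]$. Since $x_{s-1}$ is a function of $g_{s-1}$ alone, $\E[\lambda^\top z]=tN$.

The block $\hat\Sigma_{sr}$ is a function of $(g_s,g_r)$. For $s\ge r$, integrate by parts in $\lambda_s$. The derivative with respect to $g_{s+1}$ falls only on $\lambda_r$, so
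\begin{align*}
\E[\lambda_s^\top\hat\Sigma_{sr}\lambda_r]=\tr\big(\Sigma_{sr}(\Sigma^{-1})_{rs}\big).
\end{align*}
The case $s<r$ follows by transposition. Summing gives $\E[\lambda^\top\hat\Sigma\lambda]=tN$. Since $\hat\Sigma\succeq\eta\Id$, \eqref{eq:kl1} becomes
\begin{align}
2\KL(\mathsf G\,\|\,\mathsf P)\le\E\|\epsilon\|^2/\eta. \label{eq:kl2}
\end{align}

\emph{Step 3: Decomposition of $\epsilon$.} Integration by parts also gives $\E[x_s\lambda_r^\top]=\one\{s=r+1\}J$. Using $\Sigma\lambda=Y$ and $B=\cS(J)$, we get $-\epsilon_s=\sum_{r=0}^{t-1}V_{sr}$, where, with $p=x_s$, $q=x_r$ and $l=\lambda_r$,
\begin{align*}
V_{sr}=\cS\big(pq^\top-\E[pq^\top]\big)\,l+\cS\big(\E[pl^\top]\big)\,q.
\end{align*}
It remains to show that $\E\|V\|^2\le C/\eta$ for each $V=V_{sr}$. Define
\begin{align*}
U_1=\cS\big(pq^\top-\E[pq^\top]\big),\qquad U_2=\cS\big(pl^\top-\E[pl^\top]\big),\qquad U_3=\sum_a\langle X_aq,l\rangle X_a.
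\end{align*}
Skew-symmetry gives $\cS(pq^\top)l=U_3p=-\cS(pl^\top)q$. Hence
\begin{align}
V=-U_2q-\cS(\E[pq^\top])\,l, \label{eq:V}
\end{align}
and the Jacobians of $V$ with respect to $l$, $q$ and $p$ are $U_1$, $-U_2$ and $U_3$.

Write $(g_0,Y)$ as a linear function of a standard Gaussian vector. As functions of this vector, $p$ and $q$ are $C$-Lipschitz because $\|Q\|_{op}\le C$. They satisfy $\E\|p\|^4+\E\|q\|^4\le CN^2$. The vector $l$ is linear and centered, with covariance at most $\eta^{-1}\Id$. It is therefore $\eta^{-1/2}$-Lipschitz, and $\E\|l\|^4\le3N^2/\eta^2$.

\emph{Step 4: The variance of $V$.} Apply the Gaussian Poincar\'e inequality to each entry of $U_1$ and $U_2$ and sum. By \eqref{eq:b2},
\begin{align*}
\E\|U_1\|_F^2\le\frac CN\E\big[\|p\|^2+\|q\|^2\big]\le C,\qquad \E\|U_2\|_F^2\le\frac CN\E\Big[\|l\|^2+\frac{\|p\|^2}\eta\Big]\le\frac C\eta.
\end{align*}
By \eqref{eq:b1}, $\E\|U_3\|_F^2\le C/\eta$. A second application of the Poincar\'e inequality gives
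\begin{align*}
\E\|V-\E V\|^2\le C\,\E\Big[\frac{\|U_1\|_F^2}\eta+\|U_2\|_F^2+\|U_3\|_F^2\Big]\le\frac C\eta.
\end{align*}

\emph{Step 5: The mean of $V$.} By \eqref{eq:V}, $\E V=-\E[U_2q]$. Fix a deterministic unit vector $h$. The vector $U_2^\top h$ is the centered version of
\begin{align*}
\cS(lp^\top)h=\sum_a\langle X_ap,h\rangle X_al=-\cS(lh^\top)p.
\end{align*}
By \eqref{eq:b1}, its Jacobian with respect to $l$ has Frobenius norm at most $\Lambda\|p\|/N$. Its Jacobian with respect to $p$ is $-\cS(lh^\top)$. Since $\E[ll^\top]\preceq\eta^{-1}\Id$, \eqref{eq:b2} gives $\E\|\cS(lh^\top)\|_F^2\le\Lambda^2/(\eta N)$. The Poincar\'e inequality yields $\E\|U_2^\top h\|^2\le C/(\eta N)$. Therefore
\begin{align*}
\langle h,\E V\rangle^2\le\E\|U_2^\top h\|^2\ \E\|q\|^2\le C/\eta.
\end{align*}
Taking the supremum over $h$ gives $\|\E V\|^2\le C/\eta$.

Steps 3--5 show that $\E\|\epsilon\|^2\le Ct^3/\eta$. The lemma follows from \eqref{eq:kl2}.
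\end{proof}

\section{Proofs of Main Results}

\subsection{Proof of Theorem~\ref{thm:fp}}

Existence is Lemma~\ref{lem:exist} with $\eta=0$. Uniqueness is Lemma~\ref{lem:stab} with $\delta=0$. \qed

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:pfmain}

We prove the more general statement that every $(0,\rho)$-solution satisfies \eqref{eq:main} with right side $C(N^{2/3}\log^3N+\sqrt\rho\,N)$. Set $\eta=N^{-1/3}$, and let $(Q,B,J)$ be an $(\eta,0)$-solution as in Appendix~\ref{app:amp}.

\subsubsection{Planting the state evolution}

The trajectory \eqref{eq:amp} is a function $\Psi(\omega)$ of the standard Gaussian vector
\begin{align*}
\omega=\big(Q^{-1/2}g_0,\ (\xi_a),\ n_0,\dots,n_{t-1}\big).
\end{align*}
Let $\gamma$ be the law of $\omega$, and let $\nu$ have density $\frac{d\mathsf G}{d\mathsf P}\circ\Psi$ with respect to $\gamma$. Then $\Psi$ maps $\nu$ to $\mathsf G$, and $\KL(\nu\|\gamma)=\KL(\mathsf G\|\mathsf P)$.

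Talagrand's inequality \cite{tal} states that, for a standard Gaussian measure $\gamma$ and any $\nu$, there is a coupling of $\tilde\omega\sim\nu$ and $\omega\sim\gamma$ with $\E\|\tilde\omega-\omega\|^2\le2\KL(\nu\|\gamma)$. By Lemma~\ref{lem:kl},
\begin{align}
\E\|\tilde\omega-\omega\|^2\le Ct^3/\eta^2. \label{eq:t2}
\end{align}
Let $X$ be the matrix built from $\omega$. Let $\tilde X$, $\tilde n_s$ and the trajectory $(g_s,x_s)$ be built from $\tilde\omega$. Thus $X$ has the required Gaussian law. The trajectory has law $\mathsf G$ and obeys \eqref{eq:amp} exactly with $\tilde X$ and $\tilde n_s$. By \eqref{eq:flat},
\begin{align*}
\|X-\tilde X\|_F\le\sqrt{\Lambda/N}\,\|\omega-\tilde\omega\|.
\end{align*}

\subsubsection{From the last iterate to the solution}

Put $s=t-1$ and $\tau=g_s-Bx_s\in T(x_s)$. The last step of the recursion gives $Xx_s=\tau+r$, where
\begin{align*}
r=(g_t-g_s)+B(x_s-x_{s-1})-\sqrt\eta\,\tilde n_s+(X-\tilde X)x_s.
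\end{align*}
By strong monotonicity and skew-symmetry,
\begin{align*}
\frac1\Lambda\|x^*-x_s\|^2\le\langle Xx^*-\tau,x^*-x_s\rangle=\langle r,x^*-x_s\rangle.
\end{align*}
Hence $\|x^*-x_s\|\le\Lambda\|r\|$ and $\|Xx^*-\tau\|\le(\Lambda\|X\|_{op}+1)\|r\|$.

Let $\mathcal E$ be the event that $\|X\|_{op}\le C$ and $\|x_s\|\le C\sqrt N$. By Gaussian concentration, $C$ can be chosen so that $\mathbb P[\mathcal E^c]\le2e^{-N}$. On $\mathcal E$ we have $\|(X-\tilde X)x_s\|\le C\|\omega-\tilde\omega\|$. Also $\E\|\tilde n_s\|^2\le2N+2\E\|\omega-\tilde\omega\|^2$. Lemma~\ref{lem:conv} and \eqref{eq:t2} now give
\begin{align*}
\E\big[\|r\|^2\one_{\mathcal E}\big]\le C\big(\eta N+t^3/\eta^2\big).
\end{align*}
Each of $x^*$, $Xx^*$, $x_s$ and $\tau$ has fourth moment at most $CN^2$. By Cauchy--Schwarz, the event $\mathcal E^c$ contributes at most $CNe^{-N/2}\le C$ to the expectations below. With $\eta=N^{-1/3}$ and $t\le C\log N$, we obtain
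\begin{align}
\E\|x^*-x_s\|^2+\E\|Xx^*-(g_s-Bx_s)\|^2\le CN^{2/3}\log^3N. \label{eq:last}
\end{align}

\subsubsection{Removing the regularization}

Let $(Q',B',J')$ be a $(0,\rho)$-solution. Since $g_s\sim\normal(0,Q)$, Lemma~\ref{lem:stab} couples $g_s$ with $g'$, with $\delta=\eta+\sqrt\rho$. Glue this coupling to the one above along $g_s$. By \eqref{eq:last} and the triangle inequality,
\begin{align*}
\E\|x^*-x'\|^2+\E\|Xx^*-(g'-B'x')\|^2\le C\big(N^{2/3}\log^3N+\sqrt\rho\,N\big).
\end{align*}
As $\|B'\|_{op}\le C$, we may replace $B'x'$ by $B'x^*$. \qed

\subsection{Proof of Theorem~\ref{thm:value}}

Let $\tau\in T(w,u)$ and $\tau'\in T(w',u')$. Convexity in the first argument and concavity in the second give
\begin{align*}
\psi(w,u)-\psi(w',u)\le\langle\tau_w,w-w'\rangle,\qquad \psi(w',u)-\psi(w',u')\le-\langle\tau'_u,u-u'\rangle.
\end{align*}
Adding these and exchanging the two points shows that
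\begin{align*}
|\psi(x)-\psi(x')|\le(\|\tau\|+\|\tau'\|)\,\|x-x'\|.
\end{align*}
Apply this with $Xx^*\in T(x^*)$ and $g-Bx\in T(x)$. Since $\Phi(A)=\psi(x^*)+\langle u^*,(Xx^*)_u\rangle$, Theorem~\ref{thm:main} and Cauchy--Schwarz give
\begin{align*}
|\E\Phi(A)-\bar\Phi(\psi)|\le CN^{5/6}\log^{3/2}N.
\end{align*}
The saddle point is continuous in $A$ by \eqref{eq:res}, so $\Phi$ is continuously differentiable with gradient $u^*w^{*\top}$. The Poincar\'e inequality gives $\var(\Phi(A))\le\frac\Lambda N\E\|x^*\|^4\le CN$. This proves the first part.

For the second part, let $c\ge1$ be such that the constant in the first part is at most $\Lambda^c$, and set $c_1=1/(12c)$. Replacing $\psi$ by $\psi_\mu$ changes the optimal value by at most $\mu\Lambda^2N$. The operator $T+\mu\Id$ satisfies Assumption~\ref{as:T} with parameter $2\Lambda/\mu$. The total error is therefore at most
\begin{align*}
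\Lambda^2N^{1-c_1}+(2\Lambda)^cN^{11/12}\log^{3/2}N.
\end{align*}
Enlarging $c$ so that $c\ge2$, this is at most $CN^{1-c_1}$. \qed

\subsection{Proof of Theorem~\ref{thm:reduced}}

Lemma~\ref{lem:exist}, applied to $\cS_0$, gives a solution and shows that every solution has $\tr M\le CN$. Hence $\|Q-\cS(M)\|_1\le C\rho N$. Both maps satisfy the trace identity in \eqref{eq:adm}, so duality between the operator and trace norms gives $\|B-\cS(J)\|_{op}\le\Lambda\rho$.

If $C\rho\le1/(4\Lambda)$, the triple is a $(0,C\rho)$-solution for $\cS$, and the statement proved in Section~\ref{sec:pfmain} applies. Otherwise $\rho\ge1/C$. The claim then holds under any coupling, because all the vectors in \eqref{eq:main} have second moment at most $CN$. \qed

\end{document}
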